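\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\PM}{\mathbb{P}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\ic}{\mathbf{IC}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\fb}{\mathbf{f}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Quot}{\mathrm{Quot}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
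\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Tilting characters and supersingular primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the characters of tilting modules for $GL_{10}$ in large
characteristic $p$ detect whether the elliptic curve $y^2=x^3-2x+1$ is
supersingular at $p$. One explicit entry of the adjustment matrix, in the
lowest $p^2$-alcove, is $1$ at supersingular primes and $0$ at ordinary
primes. In particular, its dependence on $p$ is not governed by congruences,
nor by the splitting of $p$ in any number field.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number. A dominant weight $\mu$ of $GL_n$ gives rise to two
indecomposable tilting modules: $T(\mu)$ for the algebraic group over
$\overline{\FM}_p$, and $T_q(\mu)$ for the quantum group at a complex
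primitive $p$-th root of unity. The characters of the latter are given by
Kazhdan--Lusztig polynomials \cite{So1,So2}. Knowing the characters of the
former thus amounts to knowing the \emph{adjustment numbers}
$\alpha_p(\lambda,\mu)$, defined by
\[
\ch T(\mu)=\sum_\lambda \alpha_p(\lambda,\mu)\,\ch T_q(\lambda).
\]
If $\lambda$ and $\mu$ are partitions with at most $n<p$ parts, then
$\alpha_p(\lambda,\mu)$ is an entry of James's adjustment matrix for a
symmetric group \cite{James,Donkin}.

How do these numbers depend on $p$ when the group is fixed? For simple modules
the analogous question has a clean answer. By Andersen, Jantzen and Soergel
\cite{AJS}, their characters are given by one formula for all large $p$.
Williamson \cite{Wi} showed that ``large'' must be at least exponential in $n$,
but for a given group this concerns only finitely many primes.

Similar uniformity has been hoped for in the case of tilting modules. Andersen
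\cite{An} conjectured that $\ch T(\mu)=\ch T_q(\mu)$ in the lowest
$p^2$-alcove. Lusztig and Williamson \cite{LW1,LW2} proposed to go further by
successive ``generations'' of approximations. For $SL_3$ their second
generation is described by a billiards game whose rules are the same for all
$p$. Elias and Hazi \cite{EH} have proposed a second generation for all $SL_n$.
They also report that Speyer and Williamson have found counterexamples to
Andersen's conjecture, and that these appear to have no arithmetic component.

In this paper we show that, for $n\geq 10$, any exact rule for tilting
characters must be able to recognise the supersingular primes of the elliptic
curve
\[
E:\quad y^2=x^3-2x+1 .
\]

Write $\langle d\rangle_r$ for the weakly decreasing sequence of $r$ integers
which have sum $d$ and differ by at most one. For large $k$, define two weakly
decreasing sequences of length ten:
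\begin{equation}\label{eq:ef}
\begin{aligned}
\eb_k&=\bigl(\langle 7k+8\rangle_5,\ \langle 2k-4\rangle_5\bigr),\\
\fb_k&=\bigl(\langle 4k+6\rangle_3,\ \langle 3k+2\rangle_3,\ \langle 2k-4\rangle_4\bigr).
\end{aligned}
\end{equation}
To a weakly decreasing $\eb=(e_1,\dots,e_n)$ and a prime $p>n$ we attach the
dominant weight $\lambda_p(\eb)$ with coordinates
\[
\lambda_p(\eb)_i=p\,e_i-\#\{j: e_j<e_i\}+\#\{j:e_j>e_i\}.
\]

\begin{theorem}\label{thm:main}
Let $p=2k+1$ be a sufficiently large prime. Then, for $GL_{10}$,
\[
\alpha_p\bigl(\lambda_p(\fb_k),\lambda_p(\eb_k)\bigr)=
\begin{cases}
1&\text{if $E$ is supersingular at $p$,}\\
0&\text{if $E$ is ordinary at $p$.}
\end{cases}
\]
The same holds for every $GL_n$ with $n\geq 10$, after padding both weights
with zeros.
\end{theorem}

The two weights are partitions of $p(9p-1)/2$ with ten parts. Each part is a
quadratic polynomial in $p$ on every residue class modulo $120$. The largest
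part is about $7p^2/10$, so both weights lie in the lowest $p^2$-alcove.
Combining the theorem with results of Elkies and Serre gives:

\begin{corollary}\label{cor:frob}
The primes for which the adjustment number of Theorem \ref{thm:main} is
non-zero form an infinite set of density zero. Hence there is no Galois number
field $K$ such that, for large $p$, this number depends only on the Frobenius
class of $p$ in $K$. Nor is its vanishing equivalent, for large $p$, to the
truth in $\FM_p$ of a first-order sentence in the language of rings.
\end{corollary}

Theorem \ref{thm:main} is the case $p=2k+1$ of a statement in which $k$ and $p$
are independent. Put
\begin{equation}\label{eq:ck}
c_k=\Bigl(\Res_{x=1}+\Res_{x=-1}\Bigr)\frac{dx}{(x^3-2x+1)^{k+1}(x+1)^{2k+1}} .
\end{equation}
We will see that for large $k$ this is an integer greater than $5^k$. If
$p=2k+1$ is prime, then $c_k$ is congruent modulo $p$ to the trace of Frobenius
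of $E$.

\begin{theorem}\label{thm:ck}
There is a $k_0$ such that, for all $k\geq k_0$ and all primes $p>10$, the
number $\alpha_p(\lambda_p(\fb_k),\lambda_p(\eb_k))$ is $1$ if $p$ divides
$c_k$, and $0$ otherwise.
\end{theorem}

By \cite{RW}, these numbers are coefficients in the antispherical
$p$-canonical basis. So in the fixed type $\widetilde A_9$, at elements of
length linear in $k$, such a coefficient is controlled by an integer of size
exponential in $k$.

These results come from geometry. In \cite{JW}, Juteau and Williamson showed
that one integer, the numerator of an equivariant multiplicity, decides
$p$-smoothness of a Schubert singularity for all $p$ at once, provided the
punctured slice is $p$-smooth. Their conjecture identifying this integer with
the order of a torsion group was proved by Gui, Guo and Lin \cite{GGL}. In that
setting the integers are given by Dyer's generalised binomial coefficients (see
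the introduction of \cite{JW}). We prove a criterion of the same shape, without
any smoothness hypothesis, for a family of thick affine Schubert varieties. The
integer is again computed by localisation, and it turns out to be the period
\eqref{eq:ck}.

Let $\Bun$ be the stack of vector bundles of rank $n$ on $\PM^1$. Let
$\Bun_\eb$ be the locus of bundles isomorphic to
$\OC(\eb)=\bigoplus\OC(e_i)$. Following \cite{Ju}, the \emph{decomposition
number} $d_p(\fb,\eb)$ is the multiplicity of $\ic(\overline{\Bun_\eb},\FM_p)$
in the reduction modulo $p$ of $\ic(\overline{\Bun_\fb},\ZM_p)$.

\begin{theorem}\label{thm:geom}
There is a $k_0$ such that, for all $k\geq k_0$ and all primes $p$, the number
$d_p(\fb_k,\eb_k)$ is $1$ if $p$ divides $c_k$, and $0$ otherwise.
\end{theorem}

Here is the idea of the proof. A transversal slice to $\Bun_{\eb_k}$ is a
vector space, whose dual is a space of $5\times5$ matrices of polynomials. Over
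this dual space we construct a branched cover of degree $c_k$ whose monodromy
group is the full symmetric group. We show that the Fourier transform of our
intersection cohomology complex is generically the standard representation of
this group. That representation has a trivial composition factor modulo $p$
exactly when $p\mid c_k$. Thus we never need to understand the other strata.
The passage to tilting modules uses geometric Ringel duality and the
Finkelberg--Mirkovi\'c conjecture, proved by Bezrukavnikov and Riche \cite{BR}.

Several of the tools are due to others. Geometric Ringel duality goes back to
\cite{BBM,Yun}; see also \cite{BMF}. The Fourier transform and characteristic
cycles were applied to decomposition numbers in \cite{JuThesis} and \cite{VW}.
Our localisation on Quot schemes follows Marian and Oprea \cite{MO}. When the
rank is allowed to grow, large integers are known to occur in the
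$p$-canonical basis \cite{Wi}, and indeed every integer does \cite{GLTV}. The
point here is that the group is fixed. Corollary \ref{cor:frob} is in the
spirit of du Sautoy's example \cite{dS} of a nilpotent group whose zeta
function involves an elliptic curve.

We have not made $k_0$ explicit, and we do not claim that rank ten is minimal.
Our method also leaves open which other elliptic curves occur.

\section{Notation}

Varieties and stacks are complex and carry the classical topology. The letter
$\Bbbk$ denotes a field of coefficients. A \emph{bundle} is a vector bundle on
$\PM^1$, a \emph{subbundle} is a subsheaf with locally free quotient, and
$\omega=\OC(-2)$. We write $\hom$ and $\ext$ for the dimensions of $\Hom$ and
$\Ext^1$, and put $\chi=\hom-\ext$.

The \emph{degrees} of $\OC(\eb)$ are the integers $e_i$. A bundle $M$ is
\emph{balanced} if its degrees differ by at most one, that is, if
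$\ext(M,M)=0$. The locus in $\Bun$ of bundles isomorphic to $M$ is smooth of
codimension $\ext(M,M)$.

We put $a_+=\max(a,0)$ and write $[s^j]g$ for the coefficient of $s^j$ in a
series $g$. The symbol $O(1)$ denotes a quantity bounded by an absolute
constant.

\section{Tilting sheaves and Ringel duality}\label{sec:ringel}

Let $\Gr$ be the affine Grassmannian of $GL_n$, and let $I$ and $I^-$ be
opposite Iwahori subgroups. For $\xi\in\ZM^n$, let $O_\xi$ and $O^\xi$ be the
$I$-orbit and the $I^-$-orbit of the torus fixed point $t^\xi$. Put
$\ell(\xi)=\dim O_\xi$. The orbit $O^\xi$ is a transversal slice to $O_\xi$ at
$t^\xi$, and a one-parameter group contracts it to $t^\xi$.

Let $\BC$ be the stack of rank $n$ bundles with a full flag at $\infty$. There
is a natural map $\kappa:\Gr\to\BC$. The orbits $O^\xi$ are the preimages of
the points $\BC_\xi$ of $\BC$. The point $\BC_\xi$ has codimension $\ell(\xi)$
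and connected automorphism group. The closure order on the $\BC_\xi$ is
opposite to that on the $O_\xi$.

On $\Gr$ we have the costandard perverse sheaves $\nabla_\xi$ and the
indecomposable tilting perverse sheaves $\TC_\nu$, with coefficients in
$\Bbbk$. On $\BC$ we have the $!$-, $*$- and intermediate extensions
$\Delta^\xi$, $\nabla^\xi$ and $\ic^\xi$ of $\Bbbk_{\BC_\xi}[-\ell(\xi)]$. The
following is a numerical form of geometric Ringel duality \cite{Yun}. We give a
proof valid for all $\Bbbk$.

\begin{proposition}\label{prop:ringel}
In the Grothendieck group of any quasi-compact open substack $\BC'\subset\BC$
we have
\[
[\Delta^\xi]=\sum_\nu(\TC_\nu:\nabla_\xi)\,[\ic^\nu].
\]
\end{proposition}

\begin{proof}
Let $\Gr'$ be the union of the $O_\xi$ with $\BC_\xi\subset\BC'$. It is
projective and $\kappa(\Gr')\subset\BC'$. Fix $\TC=\TC_\nu$ supported on
$\Gr'$, and for a complex $\mathcal G$ on $\BC'$ put
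\[
H(\mathcal G)=R\Gamma(\Gr',\TC\otimes\kappa^*\mathcal G).
\]
Let $j$ be the inclusion of $O^\xi\cap\Gr'$ in $\Gr'$. We claim that
\begin{equation}\label{eq:basechange}
\TC\otimes\kappa^*\Delta^\xi=j_!j^*\TC[-\ell(\xi)],\qquad
\TC\otimes\kappa^*\nabla^\xi=j_*j^*\TC[-\ell(\xi)].
\end{equation}
The first equality is clear. For the second, let $J$ be a finite-dimensional
quotient of the pro-unipotent radical of $I$ through which it acts on $\Gr'$,
and let $a$ be the action map. By transversality each orbit is smooth over
$\BC$. Hence the map
\[
J\times\Gr'\to\Gr'\times\BC',\qquad (g,z)\mapsto(z,\kappa(gz))
\]
is smooth. As $\TC$ is $J$-equivariant, $a^*(\TC\otimes\kappa^*\nabla^\xi)$ is
the pull-back of $\TC\boxtimes\nabla^\xi$ along this map. The second equality
now follows from the K\"unneth formula and smooth base change.

Let $i$ be the inclusion of $O_\xi$. By \eqref{eq:basechange} and the
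contraction of the slice, the map $H(\Delta^\xi)\to H(\nabla^\xi)$ is the stalk
at $t^\xi$ of the natural map
\[
i^!\TC[-\ell(\xi)]\to i^*\TC[-\ell(\xi)].
\]
Since $\TC$ is tilting, both sides are concentrated in degree zero, and the
source has dimension $(\TC:\nabla_\xi)$. Since $\TC$ is indecomposable, the map
is zero unless $\xi=\nu$, when it has rank one. (A non-zero map would give an
endomorphism of $\TC_\xi$ which is not nilpotent and factors through $\TC$.)

The two halves of the perverse $t$-structure are generated under extensions by
the $\Delta^\xi[m]$ and by the $\nabla^\xi[-m]$, for $m\geq0$. So $H$ is
$t$-exact, and $H(\ic^\xi)$ is the image of $H(\Delta^\xi)\to H(\nabla^\xi)$.
Thus $\dim H(\ic^\xi)=\delta_{\xi\nu}$. It follows that the coefficient of
$[\ic^\nu]$ in $[\Delta^\xi]$ is $\dim H(\Delta^\xi)=(\TC_\nu:\nabla_\xi)$.
\end{proof}

\begin{corollary}\label{cor:ringel}
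Let $M_\Bbbk$ be the matrix with $(\xi,\nu)$-entry $(\TC_\nu:\nabla_\xi)$, for
coefficients in $\Bbbk$. Let $d$ be the matrix whose $(\xi,\nu)$-entry is the
multiplicity of $\ic^\nu_{\FM_p}$ in the reduction of $\ic^\xi_{\ZM_p}$. Then
$M_{\FM_p}=M_{\QM_p}\,d$.
\end{corollary}

\begin{proof}
Reduction modulo $p$ preserves the classes $[\Delta^\xi]$.
\end{proof}

\section{Extensions and flags}\label{sec:flags}

From now on $n=10$, and $k$ is assumed to be large. Let $A$ and $B$ be the
balanced bundles of rank $5$ with
\[
\deg A=2k-4,\qquad \deg B=7k+8 .
\]
Thus $B\oplus A=\OC(\eb_k)$. Put
\[
V=\Ext^1(B,A),\qquad V^*=\Hom(A,B\otimes\omega).
\]
These spaces have dimension $25k+35$. For $v\in V$, let $\EC_v$ be the
corresponding extension of $B$ by $A$.

The map $V\to\Bun$, $v\mapsto\EC_v$, is smooth at $0$, because
$V=\Ext^1(\EC_0,\EC_0)$. It is invariant under scaling, so it is smooth
everywhere. The preimage of $\Bun_{\eb_k}$ is $\{0\}$. Let $X^\circ$ be the
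preimage of $\Bun_{\fb_k}$, and let $X$ be its closure. Then
\begin{equation}\label{eq:slice}
d_p(\fb_k,\eb_k)=\bigl[\FM_p\otimes^L\ic(X,\ZM_p):\delta_0\bigr],
\end{equation}
where $\delta_0$ is the skyscraper sheaf at the origin.

For $i,j\geq0$, let $F_{ij}$ be the variety of pairs $(L,S)$ in which
\begin{itemize}
\item $L\subset A$ is a line subbundle of degree $i$;
\item $S\subset B$ is a subbundle of rank $3$ and degree $4k+6+j$.
\end{itemize}
We always write $U=A/L$ and $Q=B/S$, and we put $F=F_{00}$.

The degrees of $S$ are at most the largest degree of $B$. Those of $Q$ are at
least the smallest degree of $B$, and those of $U$ are at least the smallest
degree of $A$. Comparing with the total degrees shows that, up to $O(1)$, the
degrees lie in the following intervals:
\begin{equation}\label{eq:degrees}
S:\ \bigl[\tfrac65k,\tfrac75k\bigr],\qquad
Q:\ \bigl[\tfrac75k,\tfrac85k\bigr],\qquad
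U:\ \bigl[\tfrac25k,\tfrac45k\bigr].
\end{equation}
In particular:
\begin{equation}\label{eq:nohom}
\text{every map from $B$, $S$ or $Q$ to $A$, $L$ or $U$ is zero.}
\end{equation}

\begin{lemma}\label{lem:F}
The variety $F_{ij}$ is empty or smooth of dimension $3k-5i-5j$. The natural
map $\Ext^1(Q,L)\to V$ is injective. Its image has dimension $3k-2i-j$, and the
annihilator of the image is
\[
\{\theta\in V^*:\ \theta(L)\subset S\otimes\omega\}.
\]
Finally, $F$ is non-empty and irreducible.
\end{lemma}

\begin{proof}
Since $A$ and $B$ are balanced, $\ext(L,U)=\ext(S,Q)=0$. So $F_{ij}$ is smooth
of dimension
\[
\chi(L,U)+\chi(S,Q)=(2k-5i)+(k-5j).
\]
Injectivity follows from \eqref{eq:nohom}, as does the equality
$\ext(Q,L)=-\chi(Q,L)=3k-2i-j$. The annihilator is given by Serre duality.

On $F$, the line bundle $L$ ranges over a non-empty open subset of
$\PM H^0(A)$. The map sending $S$ to the bundle $Q$ is smooth, because
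$\ext(B,Q)=0$. So the locus where $Q$ is the balanced bundle $Q_0$ is dense.
This locus is parametrised by the surjections $B\to Q_0$. They form a non-empty
open subset of $\Hom(B,Q_0)$, since $B^*\otimes Q_0$ is globally generated.
\end{proof}

Let $N\subset F\times V$ be the vector bundle with fibres $\Ext^1(Q,L)$. Both
its rank and the dimension of its base are $3k$. Let $Y$ be its total space and
let $\pi:Y\to V$ be the projection, which need not be proper. A point
$(L,S,\eta)$ of $Y$ determines an extension
\[
0\to L\to W\to Q\to 0
\]
of class $\eta$. Here $L\cong\OC$, and $W$ has rank $3$ and degree $3k+2$.

\begin{lemma}\label{lem:Y}
The map sending a point of $Y$ to the triple of bundles $(S,W,U)$ is smooth.
At each point of $Y$,
\[
\dim\ker d\pi\leq\hom(S,W)+\hom(W,U).
\]
\end{lemma}

\begin{proof}
Consider the $V$-scheme of flags of subbundles $\EC'\subset\EC''\subset\EC_v$,
where $\EC'$ has rank $3$ and degree $4k+6$, and $\EC''/\EC'$ has rank $3$ and
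degree $3k+2$. We identify $Y$ with the open subscheme on which $\EC'\to B$ is
the inclusion of a subbundle and $A\to\EC_v/\EC''$ is surjective.

Given such a flag, let $S$ be the image of $\EC'$ and let $L=A\cap\EC''$. Then
$\EC''/\EC'$ is an extension of $Q$ by $L$ whose class maps to $v$. Conversely,
given $(L,S,\eta)$, pull $W$ back along $B\to Q$ to obtain $\EC'\subset\EC''$,
and push out along $L\to A$ to obtain $\EC_v$. These constructions work in
families, and they are mutually inverse by \eqref{eq:nohom}. The graded pieces
of the flag are $S$, $W$ and $U$.

The scheme of flags is the base change, along the smooth map $V\to\Bun$, of the
stack of filtered bundles. That stack is smooth over the stack of associated
graded bundles. This gives the first claim. The tangent space to a fibre of
$\pi$ has a filtration whose subquotients embed in $\Hom(S,W)$, $\Hom(W,U)$ and
$\Hom(S,U)$. The last of these is zero.
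\end{proof}

\begin{lemma}\label{lem:birational}
The variety $X$ is irreducible, $\pi(Y)\subset X$, and $\pi:Y\to X$ is
birational.
\end{lemma}

\begin{proof}
The embeddings of $A$ as a subbundle of $\OC(\fb_k)$ with balanced quotient
form an open subset of a vector space. Choosing in addition an isomorphism of
the quotient with $B$ gives a torsor under the connected group
$\mathrm{Aut}(B)$. This torsor maps onto $X^\circ$. So $X^\circ$ is irreducible
if it is non-empty.

By Lemma \ref{lem:Y}, the bundles $S$, $W$ and $U$ are balanced on a dense open
subset of $Y$. Their degrees are then $4k/3$, $k$ and $k/2$, up to $O(1)$. So
the flag splits and $\EC_v\cong\OC(\fb_k)$. Moreover, $\OC(\fb_k)$ has only one
flag with the given ranks and degrees. Hence $\pi$ is injective over $X^\circ$.
Finally, $\ext(\OC(\fb_k),\OC(\fb_k))=19k+35$, so $\dim X^\circ=6k=\dim Y$.
\end{proof}

The next estimate is what allows us to ignore the intermediate strata.

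\begin{proposition}\label{prop:estimate}
Let $h\geq1$. The set of points $(L,S,\eta)\in Y$ with $\eta\neq0$ and
$\dim\ker d\pi=h$ has codimension greater than $h$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:Y}, the locus where $W$ has a given isomorphism type has
codimension $\ext(W,W)$. So it suffices to show that, if $\eta\neq0$, then
\[
h':=\hom(S,W)+\hom(W,U)
\]
is either zero or less than $\ext(W,W)$.

Let $w_1\geq w_2\geq w_3$ be the degrees of $W$. They sum to $3k+2$. If
$w_3\leq0$, the projection $W\to\OC(w_3)$ cannot factor through $Q$. It is then
non-zero on $L\cong\OC$ and splits the extension. Hence $w_3\geq1$. Also
$\OC(w_1)$ maps non-trivially to $Q$, so $w_1\leq\frac85k+O(1)$. Let
$a=\frac25k+O(1)$ be the smallest degree of $A$.

\smallskip
\emph{Suppose first that $w_3\leq a+1$.} Then $w_2\geq k-O(1)$, so neither
$\OC(w_1)$ nor $\OC(w_2)$ maps non-trivially to $U$. Since
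$\ext(\OC(w_3),U)=0$, we get
\[
\hom(W,U)=\chi(\OC(w_3),U)=2k-4w_3 .
\]
Since $\hom(S,L)=0$, we also have $\hom(S,W)\leq\hom(S,Q)=k$. Therefore
\[
h'\leq3k-4w_3<3k-3w_3=(w_1-w_3-1)+(w_2-w_3-1)\leq\ext(W,W).
\]

\smallskip
\emph{Now suppose that $w_3>a+1$.} The degrees $u_l$ of $U$ satisfy $u_l\geq a$
and $\sum(u_l-a)=2k-4-4a$. So for any integer $w>a$,
\[
\hom(\OC(w),U)=\sum_l(u_l-w+1)_+\leq(2k-3-3a-w)_+
=\bigl(\tfrac45k-w+O(1)\bigr)_+ .
\]
By \eqref{eq:degrees} we also have
\[
\hom(S,\OC(w))\leq3\bigl(w-\tfrac65k+O(1)\bigr)_+ .
\]
Put $\bar w=k+\frac23$ and $P=\max(w_1-\bar w,\ \bar w-w_3)$. The three numbers
$w_l-\bar w$ sum to zero, so
\[
P=\sum_l(w_l-\bar w)_+=\sum_l(\bar w-w_l)_+ .
\]
Summing the two bounds over $w=w_1,w_2,w_3$ gives
\[
h'\leq4\bigl(P-\tfrac15k+O(1)\bigr)_+ .
\]
Our bounds on $w_1$ and $w_3$ give $P\leq\frac35k+O(1)$. So if $h'>0$, then
$h'\leq3P-\frac15k+O(1)$. On the other hand, $\ext(W,W)$ is at least each of
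\begin{align*}
(w_1-w_2-1)+(w_1-w_3-1)&=3(w_1-\bar w)-2,\\
(w_1-w_3-1)+(w_2-w_3-1)&=3(\bar w-w_3)-2 .
\end{align*}
Thus $\ext(W,W)\geq3P-2>h'$.
\end{proof}

\section{Localisation and residues}\label{sec:res}

Put $r=3k+2$ and $b=7k+8$. Let $\Quot$ be the scheme of subsheaves
$K\subset B^*$ of rank $2$ and degree $-r$. It is projective. Since $B$ is
balanced, it is smooth of dimension $k$. Let $\HC$ be the vector bundle of rank
$3k$ on $\Quot$ with fibres $H^0(K^*\otimes\omega)$.

Sending $(L,S)$ to $(H^0(L),Q^*)$ identifies $F$ with an open subset of
\[
\overline F=\PM H^0(A)\times\Quot\cong\PM^{2k}\times\Quot .
\]
The vector bundle $\OC(1)\boxtimes\HC$ restricts to $N^*$ on $F$.

\begin{proposition}\label{prop:chern}
The top Chern class of $\OC(1)\boxtimes\HC$ has degree $c_k$.
\end{proposition}

\begin{proof}
Call this degree $c$. Integrating over $\PM^{2k}$ shows that $c$ is the
integral over $\Quot$ of the total Chern class of $\HC$.

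Write $B=\bigoplus_{l=1}^5\OC(b_l)$. Let $(\CM^*)^5$ scale the summands of
$B^*$, with equivariant Chern classes $-t_l$. A fixed component of $\Quot$ is
given by indices $i<j$ and integers $d_1+d_2=r$. It consists of the subsheaves
\[
\OC(-d_1)\oplus\OC(-d_2)\subset\OC(-b_i)\oplus\OC(-b_j)
\]
which respect the two summands, and is isomorphic to
$\PM^{d_1-b_i}\times\PM^{d_2-b_j}$. Let $h_1,h_2$ be the hyperplane classes,
and put $y_1=h_1+t_i$ and $y_2=h_2+t_j$.

On this component $\HC$ has total Chern class
$(1+y_1)^{d_1-1}(1+y_2)^{d_2-1}$. The tangent bundle of $\Quot$ has class
$R\Hom(K,B^*)-R\Hom(K,K)$. The moving part of $R\Hom(K,K)$ has Euler class
\[
(y_1-y_2)^{d_1-d_2+1}(y_2-y_1)^{d_2-d_1+1}=(-1)^{r+1}(y_1-y_2)^2 .
\]
Hence the component contributes
\[
(-1)^{r+1}\Res_{y_1=t_i}\ \Res_{y_2=t_j}\ (y_1-y_2)^2
\prod_{s=1}^2\frac{(1+y_s)^{d_s-1}\,dy_s}{\prod_l(y_s-t_l)^{d_s-b_l+1}}
\]
to the localisation formula. This expression vanishes if $d_1<b_i$ or
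$d_2<b_j$.

To sum the contributions, put
\[
z(y)=\frac{\prod_l(y-t_l)}{1+y},\qquad
g(y)=\frac{\prod_l(y-t_l)^{b_l-1}}{1+y},
\]
so that the $s$-th factor above is $g(y_s)z(y_s)^{-d_s}dy_s$. Take the $t_l$
small and distinct, and now let $y_l(z)$ denote the local inverse of $z(y)$
with $y_l(0)=t_l$. Changing variables in each residue and summing over
$d_1+d_2=r$, we find that the equivariant integral is
\begin{equation}\label{eq:roots}
(-1)^{r+1}[z^{r-2}]\sum_{i<j}(y_i-y_j)^2g(y_i)g(y_j)
\frac{dy_i}{dz}\frac{dy_j}{dz}.
\end{equation}
The sum equals $G_0G_2-G_1^2$, where $G_m\,dz$ is the trace of the holomorphic
form $y^mg(y)\,dy$ under the degree five map $y\mapsto z$ near the origin. So
it is holomorphic in $(z,t)$ near zero, and we may set $t=0$. Then
\eqref{eq:roots} equals $c$, the $y_l$ are the five small roots of
$z=y^5/(1+y)$, and $g=y^{b-5}/(1+y)$.

We parametrise the ordered pairs $(y_1,y_2)$ of distinct small roots by
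$u=y_2/y_1$. Write $[m]=1+u+\dots+u^{m-1}$. The equation $1+y_2=u^5(1+y_1)$
gives
\[
y_1=-\frac{[5]}{u[4]},\qquad 1+y_1=-\frac1{u[4]},\qquad
z=\frac{[5]^5}{u^4[4]^4}.
\]
The twenty ordered pairs form four branches, one at each primitive fifth root
of unity $u$. By \eqref{eq:roots}, $(-1)^{r+1}2c$ is the sum of the residues at
these four points of
\[
\Omega=z^{1-r}(y_1-y_2)^2g(y_1)g(y_2)\frac{dy_2}{dz}\,dy_1 .
\]
Differentiating gives
\[
\frac{dy_2}{dz}=\frac{y_2(1+y_2)}{z(5+4y_2)},\qquad
\frac{dy_1}{5+4y_2}=\frac{du}{(1-u)u^2[4]},
\]
and therefore
\[
\Omega=z^{-r}(y_1y_2)^{b-4}\,\frac{(1-u)[5]}{u^2[4]}\,du .
\]

Finally, put $x=-(u+1+u^{-1})$, $\phi=x^2+x-1$ and $\psi=(1-x)(1+x)^2$. Then
$[5]=u^2\phi$ and $[4]^2=u^3\psi$. We obtain
\[
y_1y_2=\frac{\phi^2}{\psi},\qquad z=\frac{\phi^5}{\psi^2},\qquad
\frac{(1-u)[5]}{u^2[4]}\,du=-\frac{\phi\,dx}{1-x^2}.
\]
We have $2b-7-5r=-(k+1)$ and $2r-b+4=-k$. Since $(x-1)\phi=x^3-2x+1$, this
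gives
\[
\Omega=(-1)^k\frac{dx}{(x^3-2x+1)^{k+1}(x+1)^{2k+1}} .
\]
The four values of $u$ map two-to-one, without ramification, to the roots of
$\phi$. Also $(-1)^{r+1}(-1)^k=-1$. So $c$ is minus the sum of the residues at
the roots of $\phi$ of the form in \eqref{eq:ck}. The only other poles of that
form are $x=\pm1$. By the residue theorem, $c=c_k$.
\end{proof}

\begin{lemma}\label{lem:growth}
For large $k$ we have $c_k>5^k$.
\end{lemma}

\begin{proof}
Substituting $x=-1-s$ and $x=1-s$ in \eqref{eq:ck} gives
\begin{equation}\label{eq:series}
\begin{split}
c_k={}&[s^{2k}](2-s-3s^2-s^3)^{-k-1}\\
&+(-1)^k[s^k](1-3s+s^2)^{-k-1}(2-s)^{-2k-1}.
\end{split}
\end{equation}
Both series have positive coefficients. Evaluating the second at $s=1/6$ shows
that the second term is at most a constant times $(7776/2299)^k<3.4^k$ in
absolute value. By the saddle point estimate for large powers
\cite[Theorem VIII.8]{FS}, the $k$-th root of the first term tends to the
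reciprocal of
\[
\max_{s>0}\ s^2(2-s-3s^2-s^3).
\]
This maximum is less than that of $s^2(2-s-3s^2)$, which is attained at
$s=(\sqrt{201}-3)/24$ and is less than $1/5$.
\end{proof}

\begin{lemma}\label{lem:hasse}
Let $p=2k+1>5$ be prime. Then $c_k\equiv p+1-\#E(\FM_p)$ modulo $p$. In
particular, $p\mid c_k$ if and only if $E$ is supersingular at $p$.
\end{lemma}

\begin{proof}
By \eqref{eq:series}, the residues in \eqref{eq:ck} may be computed over
$\FM_p$. Put $f=x^3-2x+1$ and $\gamma=1/((x+1)f)$. The form in \eqref{eq:ck}
is $\gamma^pf^k\,dx$. Since $\deg f^k<2p-1$, we can write
\[
f^k\,dx=\mathsf h\,x^{p-1}dx+dG,\qquad \mathsf h\in\FM_p,\quad G\in\FM_p[x].
\]
The form $\gamma^p\,dG$ is exact, so it has no residues. For $x_0\in\FM_p$, the
form $x^{p-1}dx$ differs from $(x-x_0)^{p-1}dx$ by an exact form. Hence
$\gamma^px^{p-1}dx$ and $\gamma\,dx$ have the same residue at $x_0$. The
residues of $\gamma\,dx$ at $1$ and $-1$ are both $1/2$. So
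$c_k\equiv\mathsf h$. On the other hand,
\[
\#E(\FM_p)\equiv1+\sum_{x\in\FM_p}f(x)^k=1-\mathsf h .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:geom}}

We use the Fourier--Sato transform $\mathcal G\mapsto\widehat{\mathcal G}$ from
monodromic complexes on $V$ to monodromic complexes on $V^*$. It commutes with
change of coefficients. Over a field, and with the usual shift, it has the
following properties; see \cite{Bry} and \cite[\S3.7, \S5.5, \S10.3 and
Exercise IX.7]{KS}.
\begin{enumerate}
\item It is an equivalence which preserves perverse sheaves. It sends
$\delta_0$ to the constant perverse sheaf.
\item Its relative version commutes with $!$-direct image on the base. It sends
the constant sheaf on a subbundle to the constant sheaf on the annihilator, up
to shift.
\item In characteristic zero it preserves characteristic cycles, under the
identifications $T^*V=V\times V^*=T^*V^*$.
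\end{enumerate}

Let $Z\subset F\times V^*$ be the annihilator of $N$. By Lemma \ref{lem:F},
\[
Z=\{(L,S,\theta):\ \theta(L)\subset S\otimes\omega\}.
\]
It is smooth and irreducible of dimension $\dim V$. Let $\rho:Z\to V^*$ be the
projection, and put
\[
\mathcal K=\pi_!\,\QM_{p,Y}[\dim Y].
\]
By property (2),
\begin{equation}\label{eq:fourier}
\widehat{\mathcal K}=\rho_!\,\QM_{p,Z}[\dim V].
\end{equation}
Let $\Lambda\subset V\times V^*$ be the closure of the conormal bundle of
$X^\circ$. Let $D\subset V^*$ be the closure of its projection, that is, the
dual variety of the cone $X$. By biduality, $\Lambda$ is also the conormal
variety of $D$.

\begin{lemma}\label{lem:finite}
The map $\rho$ is finite of degree $c_k$ over the complement of a closed subset
of codimension at least $2$.
\end{lemma}

\begin{proof}
Each $\theta\in V^*$ defines a section $\sigma_\theta$ of $\OC(1)\boxtimes\HC$
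on $\overline F$. Its value at $(s,K)$ is the composite
\[
\OC\xrightarrow{\ s\ }A\xrightarrow{\ \theta\ }B\otimes\omega\to
K^*\otimes\omega .
\]
Its zero scheme in $F$ is $\rho^{-1}(\theta)$.

Suppose that $\sigma_\theta$ vanishes at a point $(s,K)$ outside $F$. Let $L$
be the saturation of $s$ and let $S$ be the kernel of $B\to K^*$. Then
$(L,S)\in F_{ij}$ for some $(i,j)\neq(0,0)$, and
$\theta(L)\subset S\otimes\omega$. By Lemma \ref{lem:F}, such $\theta$ lie in a
subset of codimension at least
\[
(3k-2i-j)-(3k-5i-5j)=3i+4j\geq3 .
\]
Away from the closure of the union of these subsets, $\rho$ is proper.

By generic smoothness, a general $\sigma_\theta$ thus has finitely many zeros,
all simple and all in $F$. By Proposition \ref{prop:chern} there are $c_k$ of
them, and $c_k>0$ by Lemma \ref{lem:growth}. So $\rho$ is generically finite
and dominant. As $Z$ is irreducible, the points with positive-dimensional fibre
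lie in a subset of codimension at least $2$.
\end{proof}

\begin{lemma}\label{lem:branch}
The variety $D$ is a hypersurface, and it is the only hypersurface along which
$\rho$ is branched.
\end{lemma}

\begin{proof}
The map $\rho$ fails to be \'etale at $(f,\theta)\in Z$ exactly when the
derivative $T_fF\to N_f^*$ of $\sigma_\theta$ is not invertible. This happens
exactly when its image is killed by some non-zero $\eta\in N_f$. The function
$\theta\circ\pi$ on $Y$ is $(f,\eta)\mapsto\langle\sigma_\theta(f),\eta\rangle$.
Hence the critical values of $\rho$ are the projections to $V^*$ of the points
of
\[
C=\{(f,\eta,\theta)\in Y\times V^*:\ \eta\neq0,\ \theta\circ d\pi_{(f,\eta)}=0\}.
\]

Let $C_h$ be the part of $C$ where $\dim\ker d\pi=h$. Its fibres over $Y$ have
dimension $\dim V-\dim Y+h$. For $h\geq1$, Proposition \ref{prop:estimate}
gives $\dim C_h<\dim V$. Since $\eta$ can be rescaled, the image of $C_h$ in
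$V^*$ then has codimension at least $2$. The set $C_0$ is a vector bundle over
an open subset of $Y$. By Lemma \ref{lem:birational} its image in $V^*$ is
dense in $D$, and $D\neq V^*$ since $\eta$ can be rescaled. So any branch
hypersurface is equal to $D$.

There is at least one branch hypersurface. Indeed $Z$ is irreducible, $c_k>1$,
and the complement in $V^*$ of a closed subset of codimension at least $2$ is
simply connected.
\end{proof}

\begin{lemma}\label{lem:monodromy}
The local monodromy of $\rho$ around $D$ is a transposition. The monodromy
group of $\rho$ is the symmetric group $\mathfrak S_{c_k}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:birational}, $\mathcal K$ agrees with $\QM_{p,X}[\dim X]$
near a general point of $X$. So $\Lambda$ has multiplicity $1$ in its
characteristic cycle. By property (3), the same holds for
$\widehat{\mathcal K}$.

Let $\theta$ be a general point of $D$. By \eqref{eq:fourier} and Lemma
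\ref{lem:finite}, the multiplicity of the conormal variety of $D$ in
$\widehat{\mathcal K}$ is $c_k-\#\rho^{-1}(\theta)$. Hence
$\#\rho^{-1}(\theta)=c_k-1$. As $Z$ is smooth, this is the number of cycles of
the local monodromy, which is therefore a transposition.

By Lemma \ref{lem:branch}, the monodromy group is generated by conjugates of
this transposition. It is transitive because $Z$ is irreducible. So it is the
full symmetric group.
\end{proof}

The permutation local system of $\rho$, on a dense open subset of $V^*$, is
therefore $\QM_p\oplus\mathcal L$. Here $\mathcal L$ is irreducible and
corresponds to the standard representation of $\mathfrak S_{c_k}$, of dimension
$c_k-1$.

\begin{lemma}\label{lem:identify}
The Fourier transform of $\ic(X,\QM_p)$ is $\ic(V^*,\mathcal L)$.
\end{lemma}

\begin{proof}
By \eqref{eq:fourier}, $\ic(V^*,\mathcal L)$ is a composition factor of
${}^pH^0(\widehat{\mathcal K})$. So it equals $\widehat{\mathcal P}$ for some
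composition factor $\mathcal P$ of ${}^pH^0(\mathcal K)$. The support of
$\mathcal P$ is contained in $X$.

The local system $\mathcal L$ has non-trivial monodromy around $D$. So
$\Lambda$ occurs in the characteristic cycle of $\widehat{\mathcal P}$, and
hence in that of $\mathcal P$. The support of $\mathcal P$ is thus all of $X$.
By Lemma \ref{lem:birational}, the only composition factor with this support is
$\ic(X,\QM_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
By \eqref{eq:slice} and property (1), $d_p(\fb_k,\eb_k)$ is the multiplicity of
the constant perverse sheaf in the reduction modulo $p$ of the Fourier
transform of $\ic(X,\ZM_p)$. On a small enough dense Zariski open subset of
$V^*$, each composition factor restricts to zero or to a shifted irreducible
local system. Only the constant sheaf restricts to the trivial one.

By Lemma \ref{lem:identify} and the Brauer--Nesbitt theorem,
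$d_p(\fb_k,\eb_k)$ is therefore the multiplicity of the trivial module in the
reduction modulo $p$ of the standard representation of $\mathfrak S_{c_k}$. We
have $c_k\geq5$. If $p\nmid c_k$, the reduction is irreducible of dimension
$c_k-1$. If $p\mid c_k$, its composition factors are the trivial module and an
irreducible module of dimension $c_k-2$.
\end{proof}

\section{The case of tilting modules}

Let $p>n$. The dominant weights in the orbit of $0$ under the $p$-dilated dot
action of the extended affine Weyl group are in natural bijection with the
$I$-orbits on $\Gr$. Write $\mu(\xi)$ for the weight corresponding to $O_\xi$.
Then $\ell(\xi)$ is the number of reflecting hyperplanes separating $\mu(\xi)$
from $0$. We use the following two known results.

\begin{theorem}\label{thm:known}
Let $p>n$.
\begin{enumerate}
\item For $\Bbbk$ of characteristic $p$ we have
$(\TC_\nu:\nabla_\xi)=\bigl(T(\mu(\nu)):\nabla(\mu(\xi))\bigr)$.
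\item For $\Bbbk$ of characteristic $0$ we have
$(\TC_\nu:\nabla_\xi)=\bigl(T_q(\mu(\nu)):\nabla_q(\mu(\xi))\bigr)$.
\end{enumerate}
\end{theorem}

Part (1) follows from the Finkelberg--Mirkovi\'c equivalence of \cite{BR}. This
identifies the extended principal block of $GL_n$ with the category of
$I$-constructible perverse $\overline{\FM}_p$-sheaves on $\Gr$, and matches
simple objects by the bijection above. It therefore matches costandard objects
and tilting objects. It is stated in \cite{BR} over a base field of any
positive characteristic other than $p$. Each multiplicity involves a single
Schubert variety, so one passes to $\CM$ as in \cite[\S6.1]{BBD}. In part (2),
both sides are values at $1$ of the same antispherical Kazhdan--Lusztig
polynomial, by \cite[\S5]{Yun} and \cite{So1,So2}; see also \cite{ABG}.

\begin{proposition}\label{prop:dictionary}
For $p>n$ and weakly decreasing $\eb,\fb\in\ZM^n$ we have
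\[
\alpha_p\bigl(\lambda_p(\fb),\lambda_p(\eb)\bigr)=d_p(\fb,\eb).
\]
\end{proposition}

\begin{proof}
By Theorem \ref{thm:known} and the definition of adjustment numbers,
$M_{\FM_p}$ is the product of $M_{\QM_p}$ with the matrix
$\bigl(\alpha_p(\mu(\xi),\mu(\nu))\bigr)$. Since $M_{\QM_p}$ is unitriangular,
Corollary \ref{cor:ringel} identifies that matrix with $d$.

The map $\BC\to\Bun$ is smooth with connected fibres. So pull-back preserves
simple perverse sheaves and decomposition numbers. The open point in the
preimage of $\Bun_\eb$ corresponds to the $I$-orbit of least dimension in the
spherical orbit of $t^\eb$. The weights attached to the $I$-orbits in this
spherical orbit are the dominant weights of the form $p\eb+w\cdot0$, with
$w\in\mathfrak S_n$. The one separated from $0$ by the fewest hyperplanes is
\[
p\eb-\sum_{e_i>e_j}(\varepsilon_i-\varepsilon_j)=\lambda_p(\eb).
\]
(Other conventions replace all bundles, or all modules, by their duals. This
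changes neither side of the proposition.)
\end{proof}

Theorem \ref{thm:ck} follows from Theorem \ref{thm:geom} and Proposition
\ref{prop:dictionary}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $GL_{10}$, combine Theorem \ref{thm:ck} with Lemma \ref{lem:hasse}.

Now let $\lambda$ and $\mu$ be partitions with at most ten parts. They are
$p$-regular. For every $n\geq10$, the multiplicities $(T(\mu):\nabla(\lambda))$
and $(T_q(\mu):\nabla_q(\lambda))$ for $GL_n$ are decomposition numbers of the
symmetric group and of its Hecke algebra \cite[Chapter 4]{Donkin}. So they do
not depend on $n$. The number $\alpha_p(\lambda,\mu)$ is determined by such
multiplicities for partitions dominating $\lambda$, and these again have at
most ten parts.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:frob}]
By Elkies \cite{El}, $E$ has infinitely many supersingular primes. Its
$j$-invariant is $55296/5$, which is not an integer. So $E$ has no complex
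multiplication, and by Serre \cite{Se} its supersingular primes have density
zero. By Chebotarev's theorem, a set of primes defined by a condition on the
Frobenius class in a number field is finite or has positive density. By Ax
\cite{Ax}, the same is true of the set of $p$ for which a given sentence holds
in $\FM_p$.
\end{proof}

\section{Some examples}

We end with two cases in which parts of the argument can be checked by hand.

\subsection{Rank two}
Take $\eb=(m+2,0)$ and $\fb=(m+1,1)$ with $m\geq5$, and let $p$ be odd. The
slice $X\subset\Ext^1(\OC(m+2),\OC)$ is the cone over a rational normal curve
of degree $m$. The numerator of its equivariant multiplicity is $m$, so by
\cite{JW} it is $p$-smooth exactly when $p\nmid m$.

Here $V^*$ is the space of binary forms of degree $m$, the variety $D$ is the
discriminant, and $\rho$ is the cover given by the roots. The argument above
gives $d_p(\fb,\eb)=1$ if $p\mid m$, and $0$ otherwise. For $SL_2$, the weight
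$\lambda_p(\eb)$ is $pm+2p-2$, and
\[
T(pm+2p-2)=T(2p-2)\otimes T(m)^{[1]} .
\]
Proposition \ref{prop:dictionary} thus recovers the familiar fact that
$\nabla(m-2)$ occurs in $T(m)$ exactly when $p\mid m$.

\subsection{Small values of $k$}
The proof of Proposition \ref{prop:chern} also applies for $k=3$ and $k=5$,
where $\Quot$ is easy to describe.

For $k=3$ we have $B=\OC(6)^4\oplus\OC(5)$ and $\Quot=\PM^3$. The total Chern
class of $\HC$ is $(1+h)^5$, so $c_3=10$. This is congruent modulo $7$ to
$8-\#E(\FM_7)=-4$.

For $k=5$ we have $B=\OC(9)^3\oplus\OC(8)^2$, and $\Quot$ is a $\PM^4$-bundle
over $\PM^1$. The total Chern class of $\HC$ is $(1+h)^7(1+y)^8$, where
$h^2=0$, $\int hy^4=1$ and $\int y^5=-2$. So
\[
c_5=7\cdot70-2\cdot56=378 .
\]
This is congruent modulo $11$ to $12-\#E(\FM_{11})=4$.

\end{document}
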